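\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}_2}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Tors}{\mathrm{Tors}}
\newcommand{\df}{\mathrm{def}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\od}{\mathrm{od}}

\begin{document}
\title{Reversible Finsler spaces with only finitely many types of prime closed geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider a Riemannian or reversible Finsler metric on a sphere or projective space of dimension at least three. Suppose that its prime closed geodesics have finitely many lengths, and that finitely many roots of unity occur as eigenvalues of their Poincar\'e maps. We prove that all its geodesics are closed. No symmetry or nondegeneracy is assumed. The same holds on every closed manifold finitely covered by one with the homotopy type of a compact simply connected homogeneous space. In particular, a reversible metric on such a manifold has infinitely many closed geodesics \emph{modulo isometries}, unless it is a Riemannian symmetric metric of rank one. This strengthens the recent solution of the closed geodesic problem on rank-one symmetric spaces, and answers a question of M.~Xu for these metrics.

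{\bf Key words:} closed geodesic, Besse metric, compact rank-one symmetric space, free loop space, Smith theory.

{\bf MSC(2020):} 53C22, 53C60, 58E10, 55P50.
\end{abstract}

\section{Introduction}

The closed geodesic problem asks for infinitely many prime closed geodesics on every closed Riemannian manifold of dimension at least two. Reversibility matters here, since Katok \cite{Ka} found irreversible Finsler spheres with finitely many. Gromoll and Meyer \cite{GM} solved the problem for simply connected manifolds whose free loop space has unbounded Betti numbers. Vigu\'e-Poirrier and Sullivan \cite{VS}, and McCleary and Ziller \cite{MZ}, showed that this covers many manifolds. We abbreviate compact rank-one symmetric space to CROSS.

\begin{theorem}\label{cite1}
Let $M$ be closed and simply connected. The mod $2$ Betti numbers of its free loop space are unbounded if the ring $H^*(M;\mathbb Q)$ needs at least two generators, or if $M$ is a homogeneous space not diffeomorphic to a CROSS.
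\end{theorem}

The rank-one spaces were treated in two preprints of 2026, by OpenAI \cite{OA} for spheres and by Chen, Deng and Zhang \cite{CDZ} in general.

\begin{theorem}\label{cite2}
Every Riemannian metric on a simply connected CROSS has infinitely many geometrically distinct closed geodesics.
\end{theorem}

A single continuous family of closed geodesics already satisfies this conclusion. Xu \cite{Xu} therefore proposed counting orbits of prime closed geodesics under $\hat G=I_0(M,F)\times S^1$, where $I_0(M,F)$ is the connected isometry group and $S^1$ shifts the parameter. For $\dim I_0(M,F)>0$, he asked whether a single orbit forces $(M,F)$ to be a Riemannian CROSS. He proved this for homogeneous Finsler spaces that are reversible or even dimensional. Both lines of work lead to one question.

\begin{question}\label{question}
If the prime closed geodesics of a reversible metric form finitely many families, must every geodesic be closed?
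\end{question}

For surfaces there are results of this kind by Mazzucchelli and Suhr \cite{MS} and by Cristofaro-Gardiner and Mazzucchelli \cite{CM}. In higher dimensions, Ginzburg, G\"urel and Mazzucchelli \cite{GGM} characterized metrics with all geodesics closed and of equal length by the coincidence of two minimax values. That coincidence is a hypothesis there, and is not derived from the set of closed geodesics.

We say that $(M,F)$ has {\it finite type} if
\begin{description}
\item{\rm (1)} its prime closed geodesics have only finitely many lengths, and
\item{\rm (2)} only finitely many roots of unity occur as eigenvalues of their linearized Poincar\'e maps.
\end{description}
The closed geodesics of a given length may be degenerate, and need not form a manifold. Our main theorem is the following.

\begin{theorem}\label{main}
Let $(M,F)$ be a closed connected reversible Finsler manifold with $\dim M\ge3$ and finite fundamental group. Assume that its universal cover is homotopy equivalent to a compact homogeneous space, or has a rational cohomology ring that needs at least two generators. Then $(M,F)$ has finite type if and only if all its geodesics are closed.
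\end{theorem}

\begin{corollary}\label{cor}
Let $(M,F)$ be as in Theorem \ref{main}.
\begin{description}
\item{\rm (1)} If there are only finitely many $\hat G$-orbits of prime closed geodesics, then $(M,F)$ is a Riemannian CROSS.
\item{\rm (2)} If the energy functional is Morse--Bott, then either all geodesics are closed or there are arbitrarily long prime closed geodesics.
\end{description}
\end{corollary}

Part (1) allows the isometry group to be finite, so it contains Theorem \ref{cite2} in dimensions at least three. For Riemannian metrics on $S^n$ with $n\ge4$, Theorem \ref{main} and the theorem of Radeschi and Wilking \cite{RW} show that finite type forces all geodesics to be closed with the same length.

Theorem \ref{main} follows from a statement about arbitrary reversible metrics. Let $\Lambda^a$ be the space of loops of energy less than $a^2$. Call $a>0$ {\it regular} if no closed geodesic has length $a$.

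\begin{theorem}\label{window}
Let $(M,F)$ be a closed reversible Finsler manifold of dimension $n\ge3$, homotopy equivalent to a simply connected CROSS. All its geodesics are closed if and only if the total dimension of $H_*(\Lambda^b,\Lambda^a;\Z)$ is bounded over all regular $a<b\le a+1$.
\end{theorem}

The proof compares a sublevel with its double by Smith theory, a tool used in a related way by Shelukhin \cite{Sh}. Three ingredients are ideas of \cite{OA} and \cite{CDZ}: a uniform filling estimate, the separation of odd and even equivariant classes, and a rank inequality for the classes that die at higher levels. We prove the versions that we need, and use no result of those preprints.

Equality in their rank inequality forces a class from $H^*(M)$ to act nontrivially on some critical level. This is absurd for isolated geodesics, but it is no obstacle for a family such as the Hopf circles. The main new step is a second rank inequality, Theorem \ref{rank2}. It measures how far the classes present in a sublevel are from being a free module over the cohomology of the projectivized tangent bundle. It forces the \emph{top} class of that bundle to act on one critical level, which must then contain every geodesic. We also replace the Borel construction for loop reversal by a finite approximation, and this lets us bound the dying classes for arbitrary critical sets.

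Katok's metrics show that reversibility cannot be dropped. We do not know whether condition (2) in the definition of finite type can be dropped, and we do not treat the remaining closed manifolds.

Section 2 collects background and the consequences of finite type. Section 3 proves the length estimates, and Section 4 computes the equivariant cohomology of the loop space. Section 5 contains the two rank inequalities. Theorem \ref{window} is proved in Section 6, and Theorem \ref{main} and its corollary in Section 7.

\section{Preliminaries}

All homology and cohomology has coefficients in $\Z$. Throughout, $(M,F)$ is closed, connected and reversible, and $n=\dim M\ge3$.

Let $\Lambda=\Lambda^\infty$ be the space of $H^1$ loops $\mathbb R/\mathbb Z\to M$, with energy $\int F(\dot\gamma)^2$. Let $\Lambda^0=M$ be the constant loops. The group $K=\langle r,\tau\rangle\cong\Z\times\Z$ acts by
\[
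(r\gamma)(t)=\gamma(-t),\qquad(\tau\gamma)(t)=\gamma(t+\tfrac12),
\]
and preserves the energy. Traversing a loop twice identifies $\Lambda^a$, $r$-equivariantly, with the fixed set of $\tau$ in $\Lambda^{2a}$.

We use the standard approximation by geodesic polygons \cite{Kl,Ra}. It reduces each sublevel $K$-equivariantly to a finite dimensional manifold, on which the energy is $C^1$, and smooth near the closed geodesics. Thus the regular numbers are open and dense, and the equivariant deformation lemma holds. For regular $a$, the pair $(\Lambda^a,M)$ is equivalent to a pair of compact $K$-manifolds. Defining sublevels by length instead of the square root of energy does not change their homology.

Let $M_0$ be a simply connected CROSS of dimension $n$. Write
\[
H^*(M_0)=\Z[h]/(h^{m+1}),\qquad d=\deg h,\qquad e=h^m,\qquad p=n+d-2.
\]
Then $d<p$ and $n\le p$, with $n=p$ only for $\mathbb{C}\mathrm P^m$, $m\ge2$. All geodesics of the symmetric metric are simple and closed, with the same length. Their $k$-fold iterates form a nondegenerate critical manifold, identified with the unit tangent bundle $SM_0$, of index
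\[
i_k=d-1+(k-1)p.
\]
The energy of this metric is perfect mod $2$ \cite{Zi}.

The following lemma is the argument of \cite{GM}, applied to whole critical levels.

\begin{lemma}\label{finite}
If $(M,F)$ has finite type, then
\begin{description}
\item{\rm (1)} $\dim H_*(\Lambda^b,\Lambda^a)$ is bounded over all regular $a<b\le a+1$;
\item{\rm (2)} $\dim H_j(\Lambda)$ is bounded for large $j$.
\end{description}
\end{lemma}

\begin{proof}
A unit interval contains a bounded number of critical values. For a critical value $s$, let $Z_s$ be the compact set of closed geodesics of length $s$. Put $C(s)=H_*(\Lambda^{s+\epsilon},\Lambda^{s-\epsilon})$ for small $\epsilon$. This finite dimensional space can be computed near $Z_s$, and it splits along any finite partition of $Z_s$ into closed sets.

Consider one commensurability class of prime lengths, written as $a_1\ell,\dots,a_q\ell$ with integers $a_i$. Let $D$ be a common multiple of all the products $a_io$, where $o$ is $1$ or the order of a root of unity in condition (2). For $s=j\ell$, put $s_1=\gcd(j,D)\ell$ and $\mu=s/s_1$.

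The nullity of the $l$-th iterate of a closed geodesic with Poincar\'e map $P$ is $\sum_{\zeta^l=1}\dim\ker(P-\zeta)$. Hence $c\mapsto c^\mu$ is a bijection $Z_{s_1}\to Z_s$ that preserves nullities. In a polygon model, the Hessian along $Z_s$ is therefore nondegenerate normal to the submanifold of $\mu$-fold iterates. The fibered Morse lemma and the Thom isomorphism give $C(s)\cong C(s_1)$, with degrees shifted by the locally constant function $\mathrm{ind}(c^\mu)-\mathrm{ind}(c)$. Only finitely many $s_1$ occur, which proves (1).

For (2), partition $Z_{s_1}$ into closed sets with as many nonzero summands as possible. In a piece with nonzero summand, the open-closed subsets carrying that summand are stable under finite intersections, so they have a common point $c_i$. An open-closed set that misses the finitely many $c_i$ contributes nothing. Thus $C(\mu s_1)$ lies in degrees $\mathrm{ind}(c_i^\mu)+O(1)$. By \cite{Bo}, $\mathrm{ind}(c_i^\mu)=\mu\Delta_i+O(1)$ with $\Delta_i\ge0$. So a bounded number of levels contribute to each large degree.
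\end{proof}

\section{Length estimates for homology classes}

In Sections 3--6, $M$ is homotopy equivalent to $M_0$. For an integer $\nu\ge1$, put
\[
Y^a=(\Lambda^a\times S^{\nu-1})/r,\qquad 0\le a\le\infty,
\]
where $r$ acts antipodally on the sphere. We prove the following.

\begin{proposition}\label{length}
After rescaling $F$, for every $\nu$ there is a constant $C$ with these properties.
\begin{description}
\item{\rm (a)} A class in $H_*(Y^a,Y^0)$ that vanishes in $H_*(Y^\infty,Y^0)$ vanishes in $H_*(Y^{a+C},Y^0)$.
\item{\rm (b)} The map $H_j(Y^a,Y^0)\to H_j(Y^\infty,Y^0)$ is zero for $a<j-C$ and onto for $a>j+C$.
\end{description}
\end{proposition}

For $\nu=1$ and spheres, (b) is the resonance theorem of Hingston and Rademacher \cite{HR}. For $\nu=1$ and Riemannian metrics, (a) is in \cite{OA} for spheres, and both parts are in \cite{CDZ}. We follow the route of \cite{CDZ} through based loops.

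Let $\Omega_{xy}$ be the space of paths from $x$ to $y$, and $\Omega_{xy}^a$ the paths of length $\ell<a$. Attaching fixed paths identifies the homology of $\Omega_{xy}$ with that of $\Omega=\Omega_{xx}$, and changes lengths by a bounded amount.

We begin with low degrees. The next lemma refines an argument of Gromov \cite{Gr}; see \cite{NR,BMW} for Riemannian statements.

\begin{lemma}\label{low}
For each $q$ there is $C$ such that a class of degree at most $q$ in $H_*(\Omega^a)$ that vanishes in $\Omega$ vanishes in $\Omega^{a+C}$.
\end{lemma}

\begin{proof}
Fix an auxiliary Riemannian metric and $\epsilon$ below its convexity radius. Take a triangulation of mesh less than $\epsilon/10$ with $x$ as a vertex. The shortest segments between vertices at distance less than $\epsilon$ form a graph $\Gamma$, which is embedded when the vertices are in general position. As $M$ is simply connected, a smooth homotopy fixing $x$ joins the identity to a map $g$ with $g(\Gamma)=x$.

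Let $\gamma$ run through a family in $\Omega^a$ parametrized by a finite complex of dimension at most $q$. For large $N$, the points $\gamma(i/N)$ map this complex to $M^{N-1}$. Move this map into the $q$-skeleton, keeping each point in its closed cell, and let $\gamma_1$ be the resulting geodesic polygon. At most $q$ of its corners are not vertices of the triangulation, so all but $2q$ of its edges lie in $\Gamma$. Hence $\gamma'=g\circ\gamma_1$ has bounded length.

Moreover, $\gamma'(t)$ is joined to $\gamma(t)$ by a path $\kappa_t$ of bounded length, continuous in $(\gamma,t)$ and constant for $t=0,1$. The loops $\gamma'|_{[0,t]}*\kappa_t*\gamma|_{[t,1]}$ deform the family inside $\Omega^{a+C_1}$ into $\Omega^{C_1}$, where $C_1$ is independent of the family. We may take $C_1$ regular for the based problem. Then $H_*(\Omega^{C_1})$ is finite dimensional, so the kernel of its map to $H_*(\Omega)$ dies at a fixed level.
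\end{proof}

By Thom's theorem, mod $2$ homology classes are represented by maps from closed manifolds. We perturb these to be smooth and transverse whenever needed, and use two operations on them.

{\bf Cutting.} Let $z:Q\to\Omega_{xx'}$ and $y\ne x,x'$. The closed manifold $Q_y=\{(u,t):z_u(t)=y\}$ has dimension $\dim Q+1-n$. Cutting $z_u$ at $t$ maps it to $\Omega_{xy}\times\Omega_{yx'}$. This defines the based coproduct $\lambda:H_*(\Omega)\to H_*(\Omega)\otimes H_*(\Omega)$ of Goresky and Hingston \cite{GH}. Clearly
\[
\lambda(z_1z_2)=\lambda(z_1)(1\otimes z_2)+(z_1\otimes1)\lambda(z_2).
\]
It is natural under homotopy equivalences, because a regular value then has an odd number of preimages.

{\bf Testing.} Let $W$ be a closed manifold with maps $f,g$ to path spaces $\Omega',\Omega''$ such that $\ell(f)+\ell(g)<a$. Let $\zeta\in H^*(\Omega'',\Omega''^{L})$. The open sets $\{\ell(f)<a-L\}$ and $\{\ell(g)<L\}$ cover $W$, so the relative cap product defines
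\[
\langle W\rangle=f_*(g^*\zeta\cap[W])\in H_*(\Omega'^{\,a-L}).
\]
This class vanishes if $W$ bounds a manifold with the same data. It also vanishes if $W=W_1\times E$, the map $f$ factors through $W_1$, and $\dim E>\deg\zeta$. Indeed, the two open sets can then be taken to be products with $E$, and the slant product $g^*\zeta/[E]$ has negative degree.

In $M_0$, every direction at $x$ is tangent to a unique projective line, a round $S^d$; for a sphere this is $M_0$ itself. Consider the loops that follow one meridian of such a line to the antipode of $x$ and return along a second one. They form a cycle $\beta$ of degree $p$. Fixing the line and one meridian gives a cycle $\alpha$ of degree $d-1$. By \cite{BS}, the classes $\beta^j$ and $\beta^j\alpha=\alpha\beta^j$ form a basis of $H_*(\Omega)$, with at most one class in each degree. Capping with the nonzero class of degree $d-1$ is a derivation, and takes $\beta^j\alpha$ to $\beta^j$.

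A generic point lies on exactly one meridian, so $\lambda(\beta)=\alpha\otimes1+1\otimes\alpha$. Hence
\begin{equation}\label{coproduct}
\lambda(\beta^j)=\sum_{i+l=j-1}\big(\beta^i\alpha\otimes\beta^l+\beta^i\otimes\alpha\beta^l\big).
\end{equation}
For a basis element $z$, let $c(z)$ be the infimum of the $a$ for which $z$ comes from $\Omega^a$. The dual cohomology class vanishes on $\Omega^a$ for $a<c(z)$.

\begin{lemma}\label{resonance}
There is $\mu>0$ such that $c(z)=\mu\deg z+O(1)$ for all basis elements $z$.
\end{lemma}

\begin{proof}
Concatenation and the cap product give
\[
c(\beta^{i+l})\le c(\beta^i)+c(\beta^l),\qquad c(\beta^l)\le c(\alpha\beta^l)\le c(\beta^l)+c(\alpha).
\]
Cut $\beta^{i+l+1}$ and test the second piece with the class dual to $\alpha\beta^l$. By (\ref{coproduct}) the result is $\beta^i$, so
\[
c(\beta^{i+l+1})\ge c(\beta^i)+c(\beta^l)-C.
\]
Thus $c(\beta^j)$ is subadditive and $c(\beta^{j-1})-C$ is superadditive. Fekete's lemma gives $jp\mu\le c(\beta^j)\le(j+1)p\mu+C$ for some $\mu\ge0$. The homology of a sublevel lies in finitely many degrees, so $c(\beta^j)\to\infty$ and $\mu>0$.
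\end{proof}

From now on, $F$ is scaled so that $\mu=1$.

\begin{lemma}\label{filling}
The constant in Lemma \ref{low} can be chosen independent of $q$.
\end{lemma}

\begin{proof}
Fix distinct points $x_1,\dots,x_4$. Let $z:Q\to\Omega^a_{x_3x_4}$ be null-homologous in $\Omega_{x_3x_4}$, with $q=\dim Q>d-1$. Choose the largest $j\ge1$ with $jp-n+1<q$. Then $q-jp\le d-1$.

Represent $\beta^j$ by $\eta:E\to\Omega^b_{x_1x_2}$. Let $\zeta\in H^{jp-n+1}(\Omega_{x_3x_2},\Omega^L_{x_3x_2})$ lift the class dual to $\alpha\beta^{j-1}$. By Lemma \ref{resonance}, we can take $b$ and $L$ equal to $jp+O(1)$. The set
\[
W=\{(o,s,u,t)\in E\times[0,1]\times Q\times[0,1]:\eta_o(s)=z_u(t)\}
\]
is a compact manifold with boundary. It has no corners, because the $x_i$ are distinct. Resolve the crossing of the two paths by setting
\[
f=\eta_o|_{[0,s]}*z_u|_{[t,1]},\qquad g=z_u|_{[0,t]}*\eta_o|_{[s,1]}.
\]
Then $\ell(f)+\ell(g)<a+b$. Test the four faces of $W$ with $\zeta$.

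On the face $s=0$, the map $f$ is independent of the factor $E$. On the face $t=1$, it is independent of the factor $Q$. Both factors have dimension greater than $\deg\zeta$, so these faces contribute zero. The faces $s=1$ and $t=0$ give
\[
\eta*z'=\eta'*z\quad\text{in }H_q(\Omega_{x_1x_4}^{a+b-L}).
\]
Here $z'\in H_{q-jp}(\Omega^{a-L}_{x_2x_4})$ and $\eta'\in H_0(\Omega^{b-L}_{x_1x_3})$ are obtained by cutting and testing $z$ and $\eta$.

The class $z'$ vanishes in the full path space, since $z$ does. By Lemma \ref{low} in degrees at most $d-1$, it vanishes at level $a-L+O(1)$. So $\eta'*z$ vanishes at level $a+O(1)$. By (\ref{coproduct}), $\eta'$ is nonzero in the full path space. It is therefore homologous, at a bounded level, to one fixed path. Attaching the reverse of that path shows that $z$ vanishes at level $a+O(1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{length}]
For an increasing family of spaces $X^a$ with union $X$, the absolute versions of (a) and (b) are together equivalent to the following, after a change of constant:
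\begin{align*}
H_j(X^a)\to H_j(X^{a+C})\quad&\text{is zero for }a<j-C,\\
H_j(X,X^a)\to H_j(X,X^{a+C})\quad&\text{is zero for }a>j+C.
\end{align*}
This follows from the exact sequence of the pair. In this form the property is unaffected by bounded shifts of level or degree. It also passes from the outer terms of a natural exact sequence to the middle term.

It holds for $\Omega$ by Lemmas \ref{resonance} and \ref{filling}. Conjugating by short paths gives it for the loops with $\gamma(0)$ in a small convex subset of $M$. The Mayer--Vietoris sequence of a finite convex cover then gives it for $\Lambda$. The same argument applies to the bundle $Y^a\to\mathbb R\mathrm P^{\nu-1}$ with fiber $\Lambda^a$. Finally, evaluation at $0$ retracts $Y^a$ onto $Y^0$, so the relative statements follow.
\end{proof}

\section{Algebraic setup and equivariant cohomology}

Write $H^*_K$, $H^*_r$ and $H^*_\tau$ for Borel cohomology. We have $H^*(BK)=\Z[v,w]$, where $v,w$ are the characters with $v(\tau)=w(r)=1$ and $v(r)=w(\tau)=0$. Every $K$-pair has the exact transfer sequence
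\begin{equation}\label{transfer}
\cdots\longrightarrow H_K^*\xrightarrow{\ v\ }H_K^*\xrightarrow{\ \res\ }H_r^*\xrightarrow{\ \tr\ }H_K^*\longrightarrow\cdots,
\end{equation}
with $\tr(y\cdot\res\,x)=\tr(y)x$. {\it Torsion} always means $v$-torsion.

Put $A=H^*_K(\Lambda,M)$ and $N=H^*_r(\Lambda,M)$. Restriction to the fixed set of $\tau$ gives a map $\phi:A\to N[v]$. Evaluation at $0$ is $r$-invariant, so $h$ and $e$ act on $N$. Let
\[
\cH=H^*(\mathbb PTM_0)=H^*(M_0)[w]/(\rho),\qquad\rho=\sum_iw_i(M_0)w^{n-i}.
\]
This is a Poincar\'e duality algebra with top class $\omega=ew^{n-1}$. Multiplication by $w$ is injective on it in degrees below $n-1$.

\begin{proposition}\label{global}
The action of $h$ and $w$ makes $N$ a free $\cH$-module, with one generator $\theta_k$ of degree $i_k$ for each $k\ge1$. Let $N_\ev$ and $N_\od$ be the summands with $k$ even and odd, and put $B=\res(\Tors A)$. Then:
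\begin{description}
\item{\rm (1)} $N_\od=B+hB$;
\item{\rm (2)} $N_\ev\subset\res\,A$;
\item{\rm (3)} every element of $\omega N_\ev$ equals $\res\,x$ for some $x$ with $\phi(x)\in\omega N[v]$;
\item{\rm (4)} some power of $w$ annihilates $A$ and $N$.
\end{description}
\end{proposition}

\begin{proof}
The statement is homotopy invariant, so take $M=M_0$ with its symmetric metric. Let $A_k$ and $N_k$ be the two kinds of cohomology of $\Lambda$ relative to a sublevel just below the $k$-th critical level. They vanish in degrees below $i_k$. They restrict to the $k$-th {\it blocks} $H_K^*(SM)\theta_k$ and $H^*_r(SM)\theta_k=\cH\theta_k$, where $\theta_k$ is the Thom class of the negative bundle. For degree reasons, $\theta_k$ extends uniquely to $A_k$. We also write $\theta_k$ for its restriction to $N_k$.

The map $\gamma\mapsto(\gamma(0),\gamma(\frac12))$ is $K$-equivariant, if $r$ acts trivially on $M\times M$ and $\tau$ exchanges the factors. Let $\cS$ be the image of $H_K^*(M\times M)$ in $H_K^*(\Lambda)$, and put $S=\res\,\cS$. Let $h'$ be the pullback of $h$ by evaluation at $\frac12$.

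{\bf Claim 1.} Let $f$ be an equivariant class of degree at most $n$, for $K$ or for $r$, pulled back from $M\times M$. If $f$ vanishes on the $k$-th critical manifold, then $f\theta_k=0$.

The class $f\theta_k$ comes from $A_{k+1}$ or $N_{k+1}$. So it is zero unless $\deg f=n=p$, in which case $M=\mathbb C\mathrm P^m$ and $f\theta_k=\epsilon\theta_{k+1}$ with $\epsilon\in\Z$. Forget the group action. Then $f$ becomes a multiple of $e$, so $\epsilon h\theta_{k+1}=0$. But $h\ne0$ on $SM$ and the energy is perfect, so $\epsilon=0$.

{\bf Claim 2.} $N=\bigoplus_k\cH\theta_k$, and $\cH\theta_k=S\theta_k+hS\theta_k$.

By Claim 1, $\rho\theta_k=0$. Thus $\theta_k$ generates a copy of $\cH$ in $N_k$ that maps isomorphically onto the block. This gives the direct sum. Claim 1 also gives $h'\theta_k\in\cH\theta_k$, and $h'\theta_k=h\theta_k$ for even $k$. The ring $S$ lies in the ring generated by $w,h,h'$. It contains $w$, the restricted transfer $h+h'$, and the restricted Steenrod square $hh'$. The identity $h^2=h(h+h')+hh'$ finishes the proof.

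{\bf Claim 3.} For odd $k$, $\cS\theta_k$ maps onto the $k$-th block of $A$. For even $k$, there is $\eta_k\in A_k$ with $\res\,\eta_k=h\theta_k$, and $\cS\theta_k+\cS\eta_k$ maps onto the block.

For odd $k$, the group $K$ acts freely on the critical manifold, so $H_K^*(SM)$ is finite dimensional. By (\ref{transfer}), its image under $\res$ has half the dimension of $\cH$. By Claim 2 the image of $S$ has at least this dimension, so the two images agree. Now apply Nakayama's lemma to $v$.

For even $k$, the element $\tau$ acts trivially on the critical manifold. So the block is $\cH[v]\theta_k$, and $\tr(h)$ vanishes on the critical manifold. By Claim 1, $\tr(h\theta_k)=\tr(h)\theta_k=0$, which gives $\eta_k$. Claim 2 and Nakayama's lemma apply again.

It follows that the $A_k$ filter $A$, with the blocks as successive quotients. Put $\mathcal T=\sum_{k\ \mathrm{odd}}\cS\theta_k\subset A$.

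{\bf Claim 4.} $\mathcal T=\Tors A=\ker\phi$, and a fixed power $v^L$ annihilates $\mathcal T$.

Let $\Delta\in H^n_\tau(M\times M)$ be the equivariant Thom class of the diagonal. An odd iterate of a simple closed geodesic has $c(0)\ne c(\frac12)$. So $\Delta\theta_k=0$ for odd $k$, by Claim 1. The localization theorem \cite{Br} identifies $H^*_\tau(M\times M)[v^{-1}]$ with $H^*(M)[v^{\pm1}]$, where $\Delta$ is the unit $\sum w_i(M)v^{n-i}$. Hence some $v^L$ is a multiple of $\Delta$, and $v^L\mathcal T=0$. Thus $\mathcal T\subset\Tors A\subset\ker\phi$.

Conversely, by Claim 3 an element outside $\mathcal T$ can be changed by $\mathcal T$ so that its leading term lies in an even block. On an even block, $\phi$ is multiplication by an Euler class that is monic in $v$. This is injective, which proves Claim 4.

Claims 2--4 give (1) and (2), and also $\res\,A=N_\ev\oplus B$. Since $w^{2n}N=0$, we have $w^{2n}A\subset\ker\phi\cap vA=v\mathcal T$. This gives (4).

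It remains to prove (3). The module $\bar A=A/\mathcal T$ is filtered with the even blocks as quotients. It embeds in $N[v]$, and $\bar A/v\bar A=N_\ev$. The equivariant Steenrod square $\hat e\in H_\tau^{2n}(M\times M)$ of $e$ restricts to $v^ne$ on the diagonal. For even $k$, put $x=\hat ew^{n-1}\theta_k\in\bar A$. Its leading term is $v^n\omega\theta_k$, and
\[
\phi(x)=v^n\omega\,\phi(\theta_k).
\]
In particular $wx=0$. The image of $x$ in $N_\ev$ is $e^2w^{n-1}\theta_k=0$. So $x=v^jx'$, where $1\le j\le n$ and $x'$ has a nonzero image $y\in N_\ev$.

This $y$ lies in $\bigoplus_{l\ge k}\cH\theta_l$ and satisfies $wy=0$. A nonzero component in $\cH\theta_l$ therefore has degree at least $i_l+n-1$. But
\[
\deg y=i_k+3n-1-j<i_{k+2}+n-1,
\]
so $y\in\cH\theta_k$. The leading term of $x'$ is $v^{n-j}\omega\theta_k$. It follows that $j=n$, $y=\omega\theta_k$ and $\phi(x')=\omega\phi(\theta_k)$. A suitable lift of $x'$ to $A$ proves (3).
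\end{proof}

Choose $\nu_0$ such that $w^{\nu_0}$ annihilates $A$ and $N$, and fix $\nu=2\nu_0$. The involution $\tau$ acts on $Y^s$, and its fixed set in $Y^{2s}$ is $Y^s$. For $0<s\le\infty$, put
\[
N(s)=H^*(Y^s,Y^0),\qquad A(s)=H^*_\tau(Y^s,Y^0).
\]

\begin{lemma}\label{truncation}
We have $A(\infty)\cong A\oplus A$ and $N(\infty)\cong N\oplus N$, with the second copies shifted by $\nu-1$. These splittings respect $v$, $w$, $h$, $\res$ and $\phi$.
\end{lemma}

\begin{proof}
Let $K$ act on $S^{l-1}$ through $w$, and let $A^{(l)}$ be the $K$-equivariant cohomology of $(\Lambda,M)\times S^{l-1}$. Thus $A^{(\nu)}=A(\infty)$. For $l\ge\nu_0$, the Gysin sequence reads
\[
0\longrightarrow A\xrightarrow{\ \pi^*\ }A^{(l)}\xrightarrow{\ \pi_!\ }A\longrightarrow0.
\]
The pushforward $\iota_!$ along $S^{\nu_0-1}\subset S^{\nu-1}$ satisfies $\pi_!\iota_!=\pi_!$ and $\iota_!\pi^*=\pi^*w^{\nu_0}=0$. So it descends to a section of $\pi_!$ for $l=\nu$. The same construction applies to $N$ and $N[v]$, and it is natural.
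\end{proof}

Hence $N(\infty)$ is a free $\cH$-module, and (1)--(3) of Proposition \ref{global} hold for $A(\infty)$ and $N(\infty)$. From now on, $N_\ev$, $N_\od$ and $B$ denote the corresponding subspaces of $N(\infty)$.

\section{Rank inequalities}

For regular $s$, let $V(s)$, $V_\ev(s)$, $V_\od(s)$ and $B(s)$ be the images in $N(s)$ of $N(\infty)$, $N_\ev$, $N_\od$ and $B$. The first three are $\cH$-modules. The number
\[
T(s)=\dim N(s)-\dim V(s)
\]
is the dimension of the kernel of $H_*(Y^s,Y^0)\to H_*(Y^\infty,Y^0)$. Note that $s$ is regular whenever $2s$ is.

The first inequality is a version of the doubling inequality of \cite{OA,CDZ}.

\begin{theorem}\label{rank1}
If $2s$ is regular, then $T(2s)\ge T(s)$. If equality holds, then
\[
B(2s)=\res(\Tors A(2s)),\qquad V(2s)=V_\ev(2s)\oplus V_\od(2s),\qquad\dim V_\ev(2s)=\dim V(s).
\]
\end{theorem}

\begin{proof}
The $\Z[v]$-module $A(2s)$ is finitely generated. Let $t$ be the number of its cyclic torsion summands. By the localization theorem, $\phi:A(2s)\to N(s)[v]$ becomes an isomorphism after inverting $v$. So $A(2s)$ has rank $\dim N(s)$, and (\ref{transfer}) gives
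\begin{equation}\label{smith}
\dim N(2s)=\dim N(s)+2t.
\end{equation}

Let $I$ be the image of $A(\infty)$ in $A(2s)$. Since $\phi(I)\subset V(s)[v]$, its rank is at most $\dim V(s)$. It has at most $t$ cyclic torsion summands. Thus
\[
\dim\res\,I\le\dim I/vI\le\dim V(s)+t.
\]
Also,
\[
\dim hB(2s)\le\dim B(2s)\le\dim\res(\Tors A(2s))=t.
\]
By (1) and (2) of Proposition \ref{global}, $V(2s)=\res\,I+hB(2s)$. Hence $\dim V(2s)\le\dim V(s)+2t$. With (\ref{smith}), this is the required inequality.

If equality holds, all these estimates are equalities. So $B(2s)=\res(\Tors A(2s))$, and $h$ maps $B(2s)$ injectively into $V(2s)/\res\,I$. As $B(2s)\subset\res\,I$, we get $\dim V_\od(2s)=2t$.

Suppose that $y=b+hb'$ lies in $V_\ev(2s)$, where $b,b'\in B(2s)$. Since $y\in\res\,I$, we have $b'=0$. Since $hy\in V_\ev(2s)\subset\res\,I$, we have $b=0$. So the sum $V_\ev(2s)+V_\od(2s)$ is direct, and the last formula follows.
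\end{proof}

For a finite dimensional $\cH$-module $X$, define its {\it defect} by
\[
\df\,X=\dim X-\dim\cH\cdot\dim\omega X.
\]
Every nonzero element of $\cH$ divides $\omega$. So elements $x_i$ with linearly independent $\omega x_i$ freely generate a submodule. Hence $\df\,X\ge0$, with equality exactly when $X$ is free. The defect is additive on direct sums.

\begin{theorem}\label{rank2}
If $2s$ is regular and $T(2s)=T(s)$, then
\[
\df\,V(2s)\ \ge\ \df\,V(s)+\df\,V_\od(2s).
\]
\end{theorem}

\begin{proof}
By Theorem \ref{rank1}, it suffices to show that $\dim\omega V_\ev(2s)\le\dim\omega V(s)$.

Choose homogeneous $y_1,\dots,y_l\in\omega N_\ev$ that restrict to a basis of $\omega V_\ev(2s)$. By (3) of Proposition \ref{global}, $y_i=\res\,x_i$ with $\phi(x_i)\in\omega N(\infty)[v]$.

By Theorem \ref{rank1}, the restricted $y_i$ remain independent modulo $B(2s)=\res(\Tors A(2s))$. So the restricted $x_i$ are independent modulo $\Tors A(2s)+vA(2s)$. They are therefore independent over $\Z[v]$ in the free module $A(2s)/\Tors A(2s)$. The map $\phi$ embeds this module in $N(s)[v]$, and sends them into $\omega V(s)[v]$. Hence $l\le\dim\omega V(s)$.
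\end{proof}

\section{Proof of Theorem \ref{window}}

Suppose that all geodesics are closed. By Wadsley's theorem \cite{Wad}, applied to the geodesic flow, they have a common period. So the flow defines a circle action on the compact unit tangent bundle, with finitely many isotropy groups. This implies finite type, and Lemma \ref{finite} gives the bound.

Conversely, assume that $\dim H_*(\Lambda^b,\Lambda^a)$ is bounded over regular $a<b\le a+1$. This assumption is unaffected by rescaling $F$.

{\bf Claim 1.} The functions $T(s)$ and $\df\,V(s)$ are bounded.

Take $C$ from Proposition \ref{length} and a regular $s'\in(s+C,s+C+1)$. By part (a),
\[
T(s)\le\dim H_*(Y^{s'},Y^s)\le\nu\dim H_*(\Lambda^{s'},\Lambda^s).
\]
The second inequality uses the $\nu$ cells of $\mathbb R\mathrm P^{\nu-1}$. The right side is bounded, as we see by subdividing $[s,s']$.

By part (b), the map $N(\infty)\to V(s)$ is injective in degrees below $s-C$ and zero in degrees above $s+C$. Let $g(s)$ count the free generators of $N(\infty)$ of degree at most $s$. Then $\dim V(s)=g(s)\dim\cH+O(1)$ and $\dim\omega V(s)=g(s)+O(1)$. So the defect is bounded.

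{\bf Claim 2.} There are arbitrarily long intervals on which $V_\od(s)$ is free for all regular $s$.

Among the regular numbers where $T$ is maximal, choose one where $\df\,V$ is largest. Both functions are constant on an open interval $J$ of regular numbers around it.

By Theorem \ref{rank1} and induction on $j$, the function $T$ is maximal at all regular points of $2^jJ$. Theorem \ref{rank2} therefore applies at each doubling. By induction and our choice, $\df\,V$ has the same value at these points as on $J$. Theorem \ref{rank2} then gives $\df\,V_\od(s)=0$ for all regular $s\in2^jJ$ with $j\ge1$.

{\bf Claim 3.} There is $s>0$ with the following property. For regular $a<s<b$ close to $s$, some $y\in N(b)$ restricts to zero in $N(a)$ and has $\omega y\ne0$.

The function $\dim V_\od$ is nondecreasing. The generators of $N_\od$ occur in degrees with bounded gaps. By part (b) of Proposition \ref{length}, this function is therefore not constant on a sufficiently long interval from Claim 2. Let $s$ be an interior point where it jumps. Then $V_\od(b)\to V_\od(a)$ is a surjection of free modules with nonzero kernel. The kernel is a direct summand, and hence free. Take $y$ to be one of its generators.

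{\bf Claim 4.} Every geodesic is closed with period $s$.

Let $Z_s$ be the set of closed geodesics of length $s$. Their initial tangent lines form a closed subset of $\mathbb PTM$. Suppose that it is a proper subset. For small $\epsilon$ and an auxiliary Riemannian metric, consider
\[
\gamma\longmapsto\exp^{-1}_{\gamma(0)}\gamma(\epsilon)-\exp^{-1}_{\gamma(0)}\gamma(-\epsilon).
\]
On a small invariant open neighborhood $U$ of $Z_s$, this vector is nonzero, changes sign under $r$, and avoids some tangent line. It defines a map from $U'=(U\times S^{\nu-1})/r$ to the complement of a point in $\mathbb PTM$. Both $e$ and $w$ are pulled back by this map. The target is a connected open manifold of dimension $2n-1=\deg\omega$, so $\omega=0$ on $U'$.

For $a$ and $b$ close to $s$, the deformation lemma moves $Y^b$ into $Y^a\cup U'$. Since $y$ vanishes on $Y^a$ and $\omega$ vanishes on $U'$, their product vanishes in $N(b)$. This contradicts Claim 3, and completes the proof of Theorem \ref{window}.

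\section{Proof of Theorem \ref{main} and applications}

\begin{proof}[Proof of Theorem \ref{main}]
A metric with all geodesics closed has finite type, as at the start of Section 6.

Assume that $(M,F)$ has finite type. A prime closed geodesic of the universal cover $\tilde M$ projects to an iterate of multiplicity at most $|\pi_1(M)|$. So $\tilde M$ has finite type as well. By (2) of Lemma \ref{finite}, the Betti numbers of its free loop space are bounded. By Theorem \ref{cite1} and our hypothesis, $\tilde M$ is homotopy equivalent to a simply connected CROSS. By (1) of Lemma \ref{finite} and Theorem \ref{window}, all geodesics of $\tilde M$ are closed. The same then holds for $M$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(1) The length and the eigenvalues of the Poincar\'e map are constant along a $\hat G$-orbit. So the metric has finite type, and all geodesics are closed.

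Let $G=I_0(M,F)$. The geodesic flow is a circle action, and the unit tangent bundle $SM$ is a finite union of orbits of the compact group $G\times S^1$. Being connected, it is a single orbit. In particular, $\dim G>0$.

As in \cite[Section 3]{Xu}, the integral curve of a nonzero Killing field through a point where its length is largest is a geodesic. So one $G$-orbit in $SM$ is invariant under the geodesic flow, and $G$ is transitive on $SM$. Each isotropy group in $M$ is compact and transitive on the indicatrix, so $F$ is Riemannian. The metric is two-point homogeneous, and hence a CROSS by \cite{Wan}.

(2) Suppose that the prime closed geodesics have bounded length. They then lie on finitely many connected critical manifolds $Z$, so they have finitely many lengths. For each $l$, the $l$-fold iterates of the geodesics in $Z$ lie on a single critical manifold, so they all have the same nullity. By the nullity formula in the proof of Lemma \ref{finite}, the orders of the roots of unity among the eigenvalues are the same for all geodesics in $Z$. Thus the metric has finite type, and Theorem \ref{main} applies.
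\end{proof}

\end{document}
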